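\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Reconstructing Models of PA]{Countable Recursively Saturated Models of Peano Arithmetic Are Determined by Their Automorphism Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\pa{{\sf PA}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\res}{\mathord{\upharpoonright}}
\DeclareMathOperator{\scl}{Scl}
\DeclareMathOperator{\ssy}{SSy}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\gap}{gap}
\newcommand{\stm}[2]{\par\bigskip{\sc #1}: {\em #2}\par\bigskip}
\newcommand{\sect}[2]{\par\bigskip\medskip{\bf \S#1.\ #2.}}

\begin{document}

\begin{abstract}
Every isomorphism of abstract groups between the automorphism groups of two countable, recursively saturated models of Peano Arithmetic is induced by a unique isomorphism between the models.
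\end{abstract}

\maketitle

The subject of this paper is a problem that goes back to the 1991 paper of Kaye, Kossak and Kotlarski \cite{kkk}.

\begin{quote}
{\em How much of a countable, recursively saturated model $\MM$ of \pa\ can be recovered from the abstract group $\aut(\MM)$}?
\end{quote}

\noindent Such a model is classified by its standard system $\ssy(\MM)$ together with its theory $\Th(\MM)$, and the two invariants have been pursued separately. Most of the work concerns arithmetically saturated models, for which Lascar \cite{la} proved the small index property. The standard system of such a model was recovered in 1995.

\stm{Theorem 1}{{\rm (Kossak--Schmerl \cite{ks})} Countable, arithmetically saturated models of \pa\ with isomorphic automorphism groups have the same standard system.}

For the theory, only partial information has been available. Kaye's description \cite{kaye} of the closed normal subgroups separates True Arithmetic from the other completions. Nurkhaidarov \cite{n} then found four completions that can be told apart. Building on joint work with Nurkhaidarov \cite{ns}, Schmerl proved the next two theorems, which to our knowledge are the strongest earlier results.

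\stm{Theorem 2}{{\rm (Schmerl \cite[Theorem 4]{s})} For countable, arithmetically saturated $\MM,\NN\models\pa$, an isomorphism $\aut(\MM)\cong\aut(\NN)$ forces the Turing jumps $\Th(\MM)'$ and $\Th(\NN)'$ to have the same degree.}

\stm{Theorem 3}{{\rm (Schmerl \cite[Theorem 6]{s})} There are arbitrarily large finite sets of Turing equivalent completions of \pa\ such that countable, arithmetically saturated models of different members of the set never have isomorphic automorphism groups.}

Question 7 of \cite{s} asks whether nonisomorphic countable, recursively saturated models can ever have isomorphic automorphism groups. It is left open there even for arithmetically saturated models. Our main theorem shows that they cannot.

\stm{Theorem 4}{Suppose that $\MM,\NN$ are countable, recursively saturated models of \pa\ and that $\alpha:\aut(\MM)\to\aut(\NN)$ is an isomorphism of abstract groups. Then there is a unique isomorphism $f:\MM\to\NN$ such that $\alpha(g)=fgf^{-1}$ for all $g\in\aut(\MM)$.}

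Thus the conclusion of Theorem~2 can be strengthened to equality of the theories, and arithmetic saturation can be weakened to recursive saturation in both Theorems~1 and~2.

\stm{Corollary 5}{For countable, recursively saturated models $\MM,\NN$ of \pa, the following are equivalent$:$
\begin{itemize}
\item[(1)] $\aut(\MM)\cong\aut(\NN)$;
\item[(2)] $\MM\cong\NN$;
\item[(3)] $\Th(\MM)=\Th(\NN)$ and $\ssy(\MM)=\ssy(\NN)$.
\end{itemize}}

We also get an infinite version of Theorem~3, which answers Questions 5.8 and 5.9 of \cite{s} affirmatively.

\stm{Corollary 6}{There are completions $T_0,T_1,T_2,\ldots$ of \pa, all of degree ${\bf 0}'$, such that countable, recursively saturated models of $T_i$ and $T_j$ have nonisomorphic automorphism groups whenever $i\neq j$. There are countable, arithmetically saturated models $\MM_i\models T_i$ that all have the same standard system.}

The proof of Theorem~4 builds $f$ directly and does not use Theorems 1--3. Through $\alpha$, one group acts on both models. We first show that the two models have the same gaps. Ramsey's Theorem then lets us express membership in a definable set by saying that two elements lie in the same gap. It follows that an equivariant map from an orbit in one model to the other model takes coded sets to coded sets. Comparing the internal cardinalities of these sets gives the isomorphism.

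Background material is collected in \S1. In \S2 we show that every subgroup of countable index contains the pointwise stabilizer of a proper cut. This also follows from a recent theorem of Bahrami \cite{ba}, and for arithmetically saturated models it follows from Lascar's theorem. Gaps are treated in \S3 and coded sets in \S4. Theorem~4 is proved in \S5, and \S6 contains the corollaries and a question.

\sect{1}{Preliminaries} Our general reference is \cite{book}. From now on, $\MM$ and $\NN$ are countable, recursively saturated models of \pa, with universes $M$ and $N$, and $G=\aut(\MM)$. The stabilizer of $a$ is $G_a$, and the pointwise stabilizer of $X$ is $G_{(X)}$. The subgroups $G_a$ are the basic neighborhoods of the identity in a Polish topology on $G$.

``Definable'' allows parameters. A set is {\it $\MM$-finite} if it is bounded and definable, and then $|A|$ denotes its cardinality as computed in $\MM$. Tuples, $\MM$-finite sets and $\MM$-finite functions are identified with their codes when they are used as parameters. We use the usual monotone pairing function and the binary coding of sets, so a code is an upper bound for whatever it codes. The Skolem closure of $a$ is $\scl(a)$.

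Recursive saturation will be used in this form: a finitely satisfiable set of formulas, with finitely many parameters, is realized in $\MM$ provided that it is recursive in the type of some element of $M$. We write $a\equiv b$ if $\tp(a)=\tp(b)$. Recall that the $\equiv$-classes are the orbits of $G$, and that $G_b\leq G_a$ iff $a\in\scl(b)$.

Fix a recursive list $\varphi_0(x,u),\varphi_1(x,u),\ldots$ of all formulas in two free variables. For $n<\omega$ and $e\in M$, the {\it $(n,e)$-table} of $a$ is the number less than $2^{ne}$ that records the truth values of $\varphi_l(a,u)$ for $l<n$ and $u<e$. We write $a\equiv^n_e b$ if $a,b$ have the same $(n,e)$-table, and $a\equiv_e b$ if this is so for all $n<\omega$. For an elementary cut $I$, we write $a\equiv_I b$ if $a,b$ have the same type over $I$. If $I$ is an elementary cut and $m>I$, then overspill gives an $e>I$ with $\la e,2^{e^2}\ra<m$, and every $(n,e)$-table is less than $2^{e^2}$.

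Let $M(a)$ be the least elementary cut containing $a$. We write $a\ll b$ if $b\notin M(a)$, that is, if $t(a)<b$ for every Skolem term $t$. The {\it gap} of $a$ is $\gap(a)=\{b:M(b)=M(a)\}$. The gaps are convex and linearly ordered, and there is no last one. Let $\Gamma(\MM)$ be the set of all gaps other than $\gap(0)$.

We need Gaifman's minimal types (\cite{ga}, \cite[Chap.~3]{book}). Every parameter-free formula that defines an unbounded set belongs to a minimal type that is recursive in $\Th(\MM)$, and so is realized in $\MM$. Every formula in a minimal type $p$ defines an unbounded set. For each Skolem term $t$, some formula in $p$ defines a set any two of whose members $x<x'$ satisfy $t(x)<x'$. For each formula $\varphi(u,x)$, some formula in $p$ defines a set on which, for every $u$, the truth value of $\varphi(u,x)$ is eventually constant.

\stm{Proposition 1.1}{Suppose that $P\neq\varnothing$ is the set of realizations in $\MM$ of a minimal type.
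\begin{itemize}
\item[(1)] If $c<c'$ are in $P$, then $0\ll c\ll c'$.
\item[(2)] If $c,c'\in P$, $a\equiv a'$, $a\ll c$ and $a'\ll c'$, then $\la a,c\ra\equiv\la a',c'\ra$.
\item[(3)] If $a\ll b$, then $a\ll c\ll b$ for some $c\in P$.
\end{itemize}}

{\it Proof}. Parts (1) and (2) follow from the properties just listed. For (2), note that the eventual truth value of $\varphi(u,x)$ and the point at which it settles are both definable from $u$. The requirements on $c$ in (3) are finitely satisfiable in $\scl(a)$. \qed

\bigskip

In particular, $\Gamma(\MM)$ is densely ordered and has no endpoints.

\stm{Lemma 1.2}{\begin{itemize}
\item[(1)] If $\gamma_0<\gamma_1$ and $\gamma<\gamma'$ are in $\Gamma(\MM)$, then there is $g\in G$ such that $\gamma<g\gamma_0<g\gamma_1<\gamma'$.
\item[(2)] Every gap that is fixed setwise by $G_b$ meets $\scl(b)$.
\end{itemize}}

{\it Proof}. (1): With $P$ as above, choose $c_0,c_1,c,c'\in P$ such that $c_0<\gamma_0<\gamma_1<c_1$ and $\gamma<c<c'<\gamma'$. By Proposition~1.1, some $g\in G$ takes $\la c_0,c_1\ra$ to $\la c,c'\ra$.

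(2): Let $a$ be in such a gap. No $x\ll a$ realizes $\tp(a/b)$. By recursive saturation, there are $\varphi(x,b)\in\tp(a/b)$ and a Skolem term $t$ such that $\varphi(x,b)$ implies $a\leq t(x)$. The least solution of $\varphi(x,b)$ is in $\gap(a)\cap\scl(b)$. \qed

\bigskip

The next two lemmas are known, and we include their short proofs. The ``if'' half of the first is due to Kotlarski, Smory\'nski and Vencovsk\'a (see \cite[Chap.~8]{book}); for the other half, compare \cite{kaye}. The second is the Moving Gaps Lemma (see \cite{kks,book}).

\stm{Lemma 1.3}{Suppose that $I$ is a proper elementary cut and $a,a'\in M$. Some $g\in G_{(I)}$ takes $a$ to $a'$ iff $a\equiv_e a'$ for some $e>I$.}

{\it Proof}. Let $g\in G_{(I)}$ and $e_0>I$. There is an $\MM$-finite $d$ such that, for $n<\omega$ and $u<e_0$, we have $\la n,u\ra\in d$ iff $\varphi_n(a,u)$. Since $d$ and $g(d)$ agree on $I$, overspill gives $e$ with $I<e\leq\min(e_0,g(e_0))$ such that they agree on all $\la n,u\ra$ with $n,u<e$. Then $a\equiv_e g(a)$.

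Conversely, let $a\equiv_e a'$ with $e>I$, and let $b\in M$. Take $e'>I$ with $\la e',2^{e'e'}\ra<e$. If $r$ is the $(n,e')$-table of $\la a,b\ra$, then ``some $\la a,x\ra$ has $(n,e')$-table $r$'' is a statement about $a$ with the parameter $\la e',r\ra<e$, so it is true of $a'$. By recursive saturation, $\la a,b\ra\equiv_{e'}\la a',b'\ra$ for some $b'$. A back-and-forth construction now yields $g$. \qed

\stm{Lemma 1.4}{Every nontrivial $g\in G$ moves arbitrarily large gaps, and hence moves arbitrarily large realizations of each minimal type realized in $\MM$.}

{\it Proof}. Suppose that $g$ fixes all sufficiently large gaps, and let $v\in M$. By recursive saturation, there is an increasing $\MM$-finite sequence $c$ of length $g(v)$ whose terms lie in distinct gaps, all fixed by $g$. Let $c'=g^{-1}(c)$. For $j<v$ we have $g(c'(j))=c(g(j))$, so $c'(j)$ and $c(g(j))$ are in the same gap. The number of terms of $c$ below $c'(j)$ is therefore $g(j)$ or $g(j)+1$. Since $g(j)$ has the same parity as $j$, this defines $g\res[0,v)$ in $\MM$. By induction, $g(j)=j$ for all $j<v$. Thus $g$ is trivial. The last clause follows from Proposition~1.1(3). \qed

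\bigskip

Two standard facts about Polish groups will be used: a closed subgroup of countable index is open, and a homomorphism with closed graph is continuous (see \cite[9.10, 14.12]{kec}). We also need the following combination of Rosendal's criterion \cite[Prop.~3.2]{bmt} with the theorem of Kechris and Rosendal \cite{kr}, extending \cite{hhls}, that ample generics imply the small index property.

\stm{Theorem 1.5}{Let the Polish group $H$ act on each $H^k$ by simultaneous conjugation. Suppose that the following hold whenever $1\leq k<\omega$.
\begin{itemize}
\item[(1)] If $W_1,W_2\subseteq H^k$ are nonempty and open, then $(H\cdot W_1)\cap W_2\neq\varnothing$.
\item[(2)] For every neighborhood $V$ of $1$ and every nonempty open $U\subseteq H^k$, there is a nonempty open $U'\subseteq U$ such that $(V\cdot W_1)\cap W_2\neq\varnothing$ for all nonempty open $W_1,W_2\subseteq U'$.
\end{itemize}
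Then each $H^k$ has a comeager orbit, and every subgroup of $H$ of countable index is open.}

\sect{2}{Subgroups of Countable Index} The following weak form of the small index property is all that the later sections require.

\stm{Theorem 2.1}{If $K\leq G$ has countable index, then $G_{(M(a))}\leq K$ for some $a\in M$.}

Bahrami's preprint \cite[Theorem~A]{ba} gives the small index property for $G_{(I)}$ whenever $I$ is a strong cut, and this implies Theorem~2.1. To keep the paper self-contained, we prove the case of her theorem in which $I$ is elementary. As in \cite{la} and \cite{ba}, the main step produces existentially closed partial automorphisms. We carry it out with colorings, whose connection with generic automorphisms comes from \cite{sgen}.

A proper cut $I$ is {\it strong} if, for every $\MM$-finite function $F$ whose domain includes $I$, there is $e>I$ such that for each $j\in I$, either $F(j)\in I$ or $F(j)>e$. It is well known that $\MM$ has a strong elementary cut. Indeed, let $S$ be a partial inductive satisfaction class for $\MM$, and let $(\MM',S')$ be a countable, conservative, proper elementary end extension of $(\MM,S)$. Then $\MM'$ is recursively saturated and has the same theory and standard system as $\MM$, so $\MM'\cong\MM$. Given an $\MM'$-finite $F$, the set $\{j\in M:F(j)\notin M\}$ is defined in $(\MM,S)$ by some formula $\xi$. Overspill applied to $\forall j<e\,(\xi(j)\rightarrow F(j)>e)$ shows that $M$ is strong in $\MM'$.

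For the rest of this section, $I$ is a strong elementary cut of $\MM$ and $H=G_{(I)}$. We have the following form of overspill.
\begin{itemize}
\item[$(*)$] If each formula in a recursive sequence $\la\xi_n(x,b):n<\omega\ra$ holds for all $x\in I$, then some $e>I$ satisfies all of them.
\end{itemize}
To see this, fix $e_0>I$. By recursive saturation, there is an $\MM$-finite $F$ on $[0,e_0)$ such that, for $n<\omega$, $F(n)$ is the least $x$ for which $x=e_0$ or $\neg\xi_n(x,b)$. Now use that $I$ is strong. By $(*)$ and Lemma~1.3, the orbits of $H$ are the $\equiv_I$-classes.

Fix $k$ with $1\leq k<\omega$. A barred letter $\bar x$ denotes a tuple $(x_0,\ldots,x_k)$. We call $\bar x$ {\it balanced} if $x_i\equiv_I x_0$ for all $i\leq k$, and {\it balanced over} $\theta\in M$ if $(\la x_i,\theta\ra)_{i\leq k}$ is balanced. Tuples $\bar x,\bar y$ are {\it compatible} if $(\la x_i,y_i\ra)_{i\leq k}$ is balanced.

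For $m\in M$, a definable $R\subseteq M^{k+1}$ is {\it $m$-unavoidable} if there is $w\in M$, called a {\it witness}, such that every $\MM$-finite coloring $\chi:[0,w)\to[0,m]$ is constant on the coordinates of some $\bar x\in R\cap[0,w)^{k+1}$. This is a first-order property of $m$ and the parameters defining $R$. It is preserved when $m$ is decreased.

\stm{Lemma 2.2}{\begin{itemize}
\item[(1)] If $R$ is definable from $\theta$ and elements of $I$, and $R$ contains a tuple balanced over $\theta$, then $R$ is $m$-unavoidable for every $m\in I$.
\item[(2)] If $R$ is $m$-unavoidable for some $m>I$, then for every $\theta$ it contains a tuple balanced over $\theta$.
\end{itemize}}

{\it Proof}. (1): Let $\bar c\in R$ be balanced over $\theta$, let $e>I$, and let $w\gg\la\bar c,\theta,e\ra$ realize a minimal type. By Proposition~1.1(2), $\bar c$ is balanced over $\la\theta,w\ra$. If $w$ were not a witness, then the least coloring $\chi$ showing this would be definable from $\theta$, $w$ and elements of $I$. Its values are in $I$, so it would be constant on $\bar c$, a contradiction.

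(2): Take $e>I$ with $2^{e^2}<m$. Coloring $x$ by the $(n,e)$-table of $\la x,\theta\ra$ gives $\bar x\in R$ such that $\la x_i,\theta\ra\equiv^n_e\la x_0,\theta\ra$ for all $i\leq k$. By recursive saturation, one $\bar x$ works for all $n<\omega$. \qed

\stm{Lemma 2.3}{Let $a,\bar c,\bar d$ be given. Suppose that for all $n<\omega$ and $e\in I$ there is $\bar x$ such that
$$\la a,\bar x\ra\equiv^n_e\la a,\bar c\ra\quad\mbox{and}\quad\la x_i,d_i\ra\equiv^n_e\la x_0,d_0\ra\ \mbox{ for all } i\leq k.$$
Then there is $h\in H_a$ such that $h(\bar c)$ is compatible with $\bar d$.}

{\it Proof}. By $(*)$, there is one $e>I$ for which the hypothesis holds for every $n$. By recursive saturation, one $\bar x$ works for this $e$ and every $n$. Lemma~1.3 gives $h\in H$ taking $\la a,\bar c\ra$ to $\la a,\bar x\ra$. \qed

\stm{Lemma 2.4}{If $\bar c,\bar d$ are balanced, then there is $h\in H$ such that $h(\bar c)$ is compatible with $\bar d$.}

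{\it Proof}. Let $n<\omega$ and $e\in I$. The set $R=\{\bar x:\la0,\bar x\ra\equiv^n_e\la0,\bar c\ra\}$ is definable from elements of $I$, since the relevant table is in $I$. By Lemma~2.2(1) it is $2^{ne}$-unavoidable, and its least witness is in $I$. Color $x$ by the $(n,e)$-table of $\la x,d_0\ra$. We get $\bar x\in R\cap I^{k+1}$ such that
$$\la x_i,d_i\ra\equiv_I\la x_i,d_0\ra\equiv^n_e\la x_0,d_0\ra\qquad(i\leq k).$$
So Lemma~2.3 applies with $a=0$. \qed

\stm{Lemma 2.5}{Suppose that $\bar a$ is balanced. There is a balanced $\bar b$, with each $b_i$ of the form $\la a_i,b'_i\ra$, such that whenever $\bar c$ and $\bar d$ are each compatible with $\bar b$, there is $h\in H_{\bar a}$ for which $h(\bar c)$ is compatible with $\bar d$.}

{\it Proof}. We will go through the formulas over $\bar a$ and $I$, adding a solution of each one whenever this keeps the set of possible outcomes unavoidable.

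By Lemma~2.2(1), the set $\{\bar x:\bar x\equiv^n_e\bar a\}$ is $e$-unavoidable for all $n<\omega$ and $e\in I$. By $(*)$ and recursive saturation, there are $e>I$ and an $\MM$-finite, $e$-unavoidable set $R$ such that $\bar x\equiv_e\bar a$ for all $\bar x\in R$.

Let $\la\psi_n(\bar x,\bar y,u):n<\omega\ra$ be a recursive list of all formulas in the displayed variables. There are $\MM$-finite sequences $\la v_j:j<e\ra$ and $D=\la D_j:j<e\ra$ such that for all $j<e$:
\begin{itemize}
\item[(a)] $\la R,e,D\res j\ra\ll v_j$;
\item[(b)] if $j=\la n,u\ra$ with $n<\omega$, then
$$D_j=\{\la\bar x,\bar y\ra:\bar x\in R,\ \bar y\in[0,v_j)^{k+1}\mbox{ and }\psi_n(\bar x,\bar y,u)\}.$$
\end{itemize}
For, the requirements involving finitely many Skolem terms and finitely many $n$ can be met by a recursion in $\MM$, and so recursive saturation applies. Let $\theta=\la R,e,D\ra$.

For $\MM$-finite $Z\subseteq[0,e)$, let $R(Z)$ be the set of all $(\la x_i,s_i\ra)_{i\leq k}$ such that $\bar x\in R$, each $s_i$ is an $\MM$-finite function with domain $Z$, and $\la\bar x,\bar s(j)\ra\in D_j$ for all $j\in Z$. Here, $\bar s(j)=(s_0(j),\ldots,s_k(j))$. For $m\leq e$, define $Z_m\subseteq[0,e)$ by the following recursion in $\MM$:
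$$j\in Z_m\iff R\big((Z_m\cap[0,j))\cup\{j\}\big)\mbox{ is $m$-unavoidable}.$$
Since $R(\varnothing)$ is a copy of $R$, induction shows that $R(Z_m)$ is $m$-unavoidable.

If $Z_m\neq Z_{m+1}$, then the least element at which they differ is in $Z_m$. Thus $Z_m\cap[0,j]$ is lexicographically nonincreasing in $m$, and
$$C_j=\{m<e:Z_m\cap[0,j]\neq Z_{m+1}\cap[0,j]\}$$
has fewer than $2^{j+1}$ elements. Apply the strength of $I$ to the function taking $\la j,l\ra$ to the $l$-th element of $C_j$ (or to $0$, if there is none). We get $m^*$ with $I<m^*\leq e$ such that $C_j\cap[0,m^*)\subseteq I$ for every $j\in I$. Each of these sets is $\MM$-finite, hence bounded in $I$. Letting $Z=Z_{m^*}$, we conclude:
\begin{itemize}
\item[(c)] for each $j\in I$ there is $m\in I$ such that $Z_m\cap[0,j]=Z\cap[0,j]$.
\end{itemize}

By Lemma~2.2(2), some $(\la x_i,s_i\ra)_{i\leq k}\in R(Z)$ is balanced over $\theta$. Since $\bar x\in R$, an element of $H$ takes $\bar x$ to $\bar a$. Applying it to all the objects just constructed preserves (a)--(c) and balance, so we may assume that $\bar x=\bar a$. Let $b_i=\la a_i,\la s_i,\theta\ra\ra$.

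\smallskip

{\sf Claim}: {\em If $\bar c$ is compatible with $\bar b$, $u\in I$ and $\psi_n(\bar a,\bar c,u)$ holds, then $j=\la n,u\ra$ is in $Z$, and therefore $\psi_n(\bar a,\bar s(j),u)$ holds.}

\smallskip

Let $Y=Z\cap[0,j)$; its code is in $I$. Define $R'$ just as $R(Y\cup\{j\})$ was defined, but with the condition $\psi_n(\bar x,\bar y,u)$ in place of $\la\bar x,\bar y\ra\in D_j$. Then $R'$ is definable from $R$, $D\res j$ and elements of $I$. It contains the tuple whose $i$-th coordinate is
$$\big\la a_i,\ (s_i\res Y)\cup\{\la j,c_i\ra\}\big\ra,$$
and this tuple is balanced over $\theta$ because $\bar c$ is compatible with $\bar b$. Let $m$ be as in (c). By Lemma~2.2(1), $R'$ is $m$-unavoidable. Its least witness $w$ is definable from $R$, $D\res j$ and numbers less than $e$, so $w<v_j$ by (a). By (b),
$$R'\cap[0,w)^{k+1}\subseteq R(Y\cup\{j\}).$$
Hence $R(Y\cup\{j\})$ is $m$-unavoidable. Since $Y=Z_m\cap[0,j)$, we get $j\in Z_m$, and so $j\in Z$. This proves the claim.

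\smallskip

Now let $\bar c,\bar d$ be compatible with $\bar b$, and let $n<\omega$ and $e'\in I$. The condition $\la\bar a,\bar y\ra\equiv^n_{e'}\la\bar a,\bar c\ra$ on $\bar y$ is expressed by a formula whose parameters are $\bar a$ and an element of $I$, and $\bar c$ satisfies it. By the claim, so does $\bar s(j)$ for some $j\in Z\cap I$. Since $\bar b$ is compatible with $\bar d$, so is $\bar s(j)$. Lemma~2.3 finishes the proof. \qed

\bigskip

{\it Proof of Theorem 2.1}. The sets
$$U(\bar a)=\{(g_1,\ldots,g_k)\in H^k:g_i(a_0)=a_i\mbox{ for }1\leq i\leq k\}$$
form a base for $H^k$. The set $U(\bar a)$ is nonempty iff $\bar a$ is balanced, and it meets $U(\bar b)$ iff $\bar a,\bar b$ are compatible. Also, $h\cdot U(\bar a)=U(h(\bar a))$. Thus Lemma~2.4 gives (1) of Theorem~1.5. For (2), choose a balanced $\bar a$ with $U(\bar a)\subseteq U$ and $H_{\bar a}\subseteq V$, and let $U'=U(\bar b)$, where $\bar b$ comes from Lemma~2.5. It follows that $K\cap H$ is open in $H$, so it contains some $H_b$. Any $a$ that is above both $I$ and $b$ is as required. \qed

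\sect{3}{Recognizing Gaps} Throughout \S\S3--5, $\alpha:\aut(\MM)\to\aut(\NN)$ is a fixed isomorphism of abstract groups. We let $G$ act on $N$ by $gy=\alpha(g)(y)$. Thus $G$ is the full automorphism group of each of the two models, and each model gives it a Polish topology. The situation is symmetric, so everything that we prove also holds with $\MM$ and $\NN$ interchanged.

In this section we show that the two topologies agree and that the gaps of the two models correspond. Stabilizers of elementary cuts were characterized in the {\em topological} group by Kotlarski and Kaye \cite{kk} for models of True Arithmetic; see also \cite[Chap.~9]{book} and \cite{ns}. The argument here does not assume continuity.

For $\gamma=\gap(a)\in\Gamma(\MM)$, let $L_\gamma=G_{(M(a))}$. Define $L_\delta\leq G$ for $\delta\in\Gamma(\NN)$ in the same way, using the action on $N$. Note that $gL_\gamma g^{-1}=L_{g\gamma}$. The first lemma says that the gaps are exactly the places at which the chain of the groups $L_\gamma$ jumps. Its two parts are special cases of theorems of Smory\'nski (see \cite[Theorem~8.4.2]{book}) and Kaye \cite{kaye}.

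\stm{Lemma 3.1}{\begin{itemize}
\item[(1)] If $\gamma\in\Gamma(\MM)$, then $L_\gamma$ is a proper subgroup of $\bigcap_{\gamma'<\gamma}L_{\gamma'}$. In particular, $\gamma\mapsto L_\gamma$ is strictly decreasing.
\item[(2)] Suppose that $\Gamma(\MM)$ is partitioned into nonempty sets $\Gamma_0<\Gamma_1$, where $\Gamma_0$ has no last element and $\Gamma_1$ has no first. Then $\bigcap_{\gamma\in\Gamma_0}L_\gamma$ is contained in the closure of $\bigcup_{\gamma\in\Gamma_1}L_\gamma$.
\end{itemize}}

{\it Proof}. (1): Let $a\in\gamma$ and $I=\{x:x\ll a\}$. Take $e>I$ with $2^{e^2}<a$. By the pigeonhole principle and recursive saturation, there are distinct $x,x'<a$ with $x\equiv_e x'$. By Lemma~1.3, some element of $G_{(I)}$ moves $x$.

(2): Let $I$ be the union of $\gap(0)$ and the gaps in $\Gamma_0$, and let $g\in G_{(I)}$ and $a\in M$. By Lemma~1.3, $a\equiv_e g(a)$ for some $e>I$. Choose $\gamma\in\Gamma_1$ below $\gap(e)$. By Lemma~1.3 again, some element of $L_\gamma$ agrees with $g$ at $a$. \qed

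\stm{Lemma 3.2}{If $\gamma<\gamma'$ are in $\Gamma(\MM)$, then there is $\delta\in\Gamma(\NN)$ such that $L_{\gamma'}<L_\delta<L_\gamma$.}

{\it Proof}. For $y\in N$, let $\Sigma(y)=\{\beta\in\Gamma(\MM):L_\beta\leq G_y\}$. This is a final segment of $\Gamma(\MM)$, and $\Sigma(gy)=g\Sigma(y)$. Since $G_y$ has countable index, $\Sigma(y)$ is nonempty by Theorem~2.1.

Let $P\neq\varnothing$ be the set of realizations in $\NN$ of a minimal type. We claim that if $y\ll z\in P$, then $\Sigma(z)\subseteq\Sigma(y)$. Take $\beta\in\Sigma(y)$. As $L_\beta$ is nontrivial, Lemma~1.4 gives $z'\in P$ with $y\ll z'$ and $\beta\notin\Sigma(z')$. Hence $\Sigma(z')\subseteq\Sigma(y)$. By Proposition~1.1(2), some $g\in G_y$ takes $z'$ to $z$, and applying $g$ proves the claim.

Given $\delta\in\Gamma(\NN)$, take $z\in P$ above $\delta$ and $\beta\in\Sigma(z)$. The claim shows that $L_\beta\leq L_\delta$. Symmetrically, every $L_\beta$ contains some $L_\delta$. So there are $\gamma_0<\gamma_1$ and $\delta_0$ such that $L_{\gamma_1}\leq L_{\delta_0}\leq L_{\gamma_0}$. With $g$ as in Lemma~1.2(1), let $\delta=g\delta_0$. \qed

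\bigskip

For $\gamma\in\Gamma(\MM)$, define
\begin{align*}
\Delta_0(\gamma)&=\{\delta\in\Gamma(\NN):L_\delta\geq L_{\gamma'}\mbox{ for some }\gamma'<\gamma\},\\
\Delta_1(\gamma)&=\{\delta\in\Gamma(\NN):L_\delta\leq L_{\gamma'}\mbox{ for some }\gamma'>\gamma\}.
\end{align*}
These sets are disjoint, and they depend equivariantly on $\gamma$. By Lemma~3.2 and the density of $\Gamma(\MM)$, the first is a nonempty initial segment with no last element, and the second is a nonempty final segment with no first element. For the same reasons,
\begin{equation}\label{meet}
\gamma<\gamma'\ \Longrightarrow\ \Delta_1(\gamma)\cap\Delta_0(\gamma')\neq\varnothing.
\end{equation}

\stm{Lemma 3.3}{The two topologies on $G$ coincide.}

{\it Proof}. By (\ref{meet}), the map $\Delta_0$ is one-to-one, so the setwise stabilizer of $\gamma\in\Gamma(\MM)$ is also the setwise stabilizer of $\bigcup\Delta_0(\gamma)\subseteq N$. This subgroup is open in the $\MM$-topology. In the $\NN$-topology it is closed and has countable index, so it is open there too.

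Suppose that a sequence $\la g_n:n<\omega\ra$ converges to $g$ in one topology and to $g'$ in the other. For each $\gamma\in\Gamma(\MM)$, we have $g\gamma=g_n\gamma=g'\gamma$ for all large $n$. By Lemma~1.4, $g=g'$. So the identity map between the two Polish groups has a closed graph, and it is continuous in both directions. \qed

\stm{Lemma 3.4}{There is a $G$-equivariant order isomorphism $\gamma\mapsto\gamma^*$ from $\Gamma(\MM)$ onto $\Gamma(\NN)$.}

{\it Proof}. Fix $\gamma$. If $\Delta_0(\gamma)\cup\Delta_1(\gamma)=\Gamma(\NN)$, then Lemma~3.1(2) for $\NN$ and Lemma~3.3 give
$$\bigcap_{\gamma'<\gamma}L_{\gamma'}\ \subseteq\bigcap_{\delta\in\Delta_0(\gamma)}L_\delta\ \subseteq\ \overline{\bigcup_{\delta\in\Delta_1(\gamma)}L_\delta}\ \subseteq\ L_\gamma,$$
contradicting Lemma~3.1(1). Next, suppose that $\delta<\delta'$ are both outside $\Delta_0(\gamma)\cup\Delta_1(\gamma)$. Two applications of Lemma~3.2, with the models interchanged, give $\gamma_1<\gamma_2$ such that $L_\delta>L_{\gamma_1}>L_{\gamma_2}>L_{\delta'}$. But $\delta\notin\Delta_0(\gamma)$ implies $\gamma\leq\gamma_1$, and $\delta'\notin\Delta_1(\gamma)$ implies $\gamma_2\leq\gamma$, which is impossible.

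So exactly one $\gamma^*\in\Gamma(\NN)$ lies outside $\Delta_0(\gamma)\cup\Delta_1(\gamma)$. The map $\gamma\mapsto\gamma^*$ is equivariant, and it is strictly increasing by (\ref{meet}). We have $L_\delta>L_\gamma$ for all $\delta<\gamma^*$, and $L_\delta<L_\gamma$ for all $\delta>\gamma^*$. Therefore the analogous map from $\Gamma(\NN)$ to $\Gamma(\MM)$ takes $\gamma^*$ to $\gamma$. By symmetry, the two maps are inverse to each other. \qed

\bigskip

Extend this isomorphism by matching the two least gaps. For $x\in M$ and $y\in N$, write $[x]=\gap(x)^*$ and $[y]=\gap(y)$. If $G_y\leq G_x$, then $G_y$ fixes $[x]$, so Lemma~1.2(2) has the following consequence.

\stm{Corollary 3.5}{If $x\in M$, $y\in N$ and $G_y\leq G_x$, then $[x]=[t(y)]$ for some Skolem term $t$. In particular, $[x]\leq[y]$.}

\sect{4}{Recognizing Coded Sets} An {\it orbit map} from $\NN$ to $\MM$ is a function $\rho:Y\to M$, where $Y\subseteq N$ is an orbit of $G$, such that $\rho(gy)=g\rho(y)$ for all $g\in G$ and $y\in Y$. There is an orbit map taking $y$ to $x$ iff $G_y\leq G_x$. By Lemma~3.3, every $x\in M$ is a value of some orbit map.

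We call $A\subseteq N$ {\it pure} if it is nonempty, $\NN$-finite and contained in a single orbit. Pure subsets of $M$ are defined in the same way. A product $A\times A'$ is regarded as a set of codes of pairs. The aim of this section is to show that orbit maps take pure sets to pure sets.

The first lemma allows us to introduce a parameter from $M$ without destroying the purity of a subset of $N$.

\stm{Lemma 4.1}{Suppose that $\rho:Y\to M$ is an orbit map, $A\subseteq Y$ is pure and $a\in M$. Then there is $v\in M$ such that$:$
\begin{itemize}
\item[(1)] $a\ll v$, and $\rho(y)\ll v$ for all $y\in A$;
\item[(2)] for every $d\in M$ there are $g\in G$ and $z\in N$ such that $gv\in\gap(v)$, $G_z\leq G_{gd}$ and $A\times\{z\}$ is pure.
\end{itemize}}

{\it Proof}. Let $u\in N$ realize a minimal type, with $[u]$ above both $[a]$ and $[\max A]$. Choose $v\in M$ with $[v]=[u]$. Then (1) holds by Corollary~3.5. By Proposition~1.1(2), $A\times\{u\}$ is pure.

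Given $d$, choose $z_0\in N$ with $G_{z_0}\leq G_d$. Consider the conditions on $z$ saying that $\la u,z\ra\equiv\la u,z_0\ra$ and that, for each formula $\varphi$,
$$\forall y,y'\in A\ \big(\varphi(y,z)\leftrightarrow\varphi(y',z)\big).$$
Every element of $\scl(u)$ satisfies the displayed conditions, and every formula in $\tp(z_0/u)$ has a solution in $\scl(u)$. By recursive saturation, there is such a $z$. Let $g\in G_u$ take $z_0$ to $z$. Then $G_z\leq G_{gd}$ and $[gv]=[gu]=[v]$. \qed

\bigskip

The next lemma is the main step in the proof of Theorem~4.

\stm{Lemma 4.2}{Suppose that $\rho:Y\to M$ is an orbit map and $A\subseteq Y$ is pure.
\begin{itemize}
\item[(1)] The set $\rho[A]$ has a least element.
\item[(2)] If $B\subseteq M$ is definable in $\MM$, then $A\cap\rho^{-1}[B]$ is $\NN$-finite.
\end{itemize}}

{\it Proof}. Choose $a\in M$ such that $G_a$ fixes the code of $A$, and let $v$ be as in Lemma~4.1. There is an $\MM$-finite sequence $w=\la w_i:i<2v\ra$ such that:
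\begin{itemize}
\item[(a)] $w_i\ll w_j$ whenever $i<j<2v$;
\item[(b)] $c\equiv_v c'$ whenever $c,c'$ are $\MM$-finite subsequences of $w$ of length $v$.
\end{itemize}
To see that these conditions are finitely satisfiable, fix a Skolem term $t$ and $n<\omega$. Working in $\MM$, take a sufficiently long increasing sequence in which $t(x)<x'$ whenever $x$ precedes $x'$. Color its subsequences of length $v$ by their $(n,v)$-tables. The finite Ramsey Theorem, which is provable in \pa, gives a homogeneous subsequence of length $2v$.

Let $c=\la w_{2x}:x<v\ra$. Apply Lemma~4.1(2) with $d=c$, and replace $v,w,c$ by their images under the resulting $g$. This preserves (a) and (b). It also preserves Lemma~4.1(1), since $v$ stays in its gap. We now have $z\in N$ such that $G_z\leq G_c$ and $A\times\{z\}$ is pure.

Fix $y_0\in A$. The element $c(\rho(y_0))$ is fixed by $G_{\la y_0,z\ra}$. By Corollary~3.5, there is a Skolem term $t$ such that $[c(\rho(y_0))]=[t(y_0,z)]$. Every $y\in A$ is the image of $y_0$ under some element of $G_z$, and $G_z$ fixes $c$. So the same term works for all of $A$:
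\begin{equation}\label{one}
[c(\rho(y))]=[t(y,z)]\qquad(y\in A).
\end{equation}

By (a) and (\ref{one}), if $y,y'\in A$ and $\rho(y)<\rho(y')$, then $t(y,z)<t(y',z)$. Hence an element of $A$ that minimizes $t(y,z)$ also minimizes $\rho(y)$. This proves the first assertion.

For the second, define a subsequence $c_B$ of $w$ of length $v$ by
$$c_B(x)=\begin{cases}w_{2x}&\mbox{if }x\in B,\\ w_{2x+1}&\mbox{if }x\notin B.\end{cases}$$
Since $a<v$, condition (b) gives $g_B\in G_a$ such that $g_Bc=c_B$. Let $z_B=g_Bz$. As $g_B$ permutes $A$, applying it to (\ref{one}) yields
$$[c_B(\rho(y))]=[t(y,z_B)]\qquad(y\in A).$$
By (a), for $x<v$ we have $x\in B$ iff $c(x)$ and $c_B(x)$ are in the same gap. Thus, for $y\in A$,
$$\rho(y)\in B\iff t(y,z)\mbox{ and }t(y,z_B)\mbox{ are in the same gap of }\NN.$$
Let $t_0,t_1,\ldots$ be a recursive list of the unary Skolem terms. We have shown that $A\cap\rho^{-1}[B]$ is the union of the sets
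$$E_n=\{y\in A:t(y,z)\leq t_n(t(y,z_B))\mbox{ and }t(y,z_B)\leq t_n(t(y,z))\}.$$
The same argument, applied to $M\setminus B$, expresses $A\setminus\rho^{-1}[B]$ as the union of a recursive sequence of sets $E'_n$ defined from $A$, $z$ and $z_{M\setminus B}$. By the recursive saturation of $\NN$, finitely many of the sets $E_n,E'_n$ cover $A$. Hence $A\cap\rho^{-1}[B]$ is the union of finitely many of the $E_n$. \qed

\stm{Lemma 4.3}{Suppose that $\rho:Y\to M$ is an orbit map and $A\subseteq Y$ is pure. Then $\rho[A]$ is contained in a pure subset of $M$.}

{\it Proof}. All elements of $\rho[A]$ realize the same type $p$. Let $\theta_0,\theta_1,\ldots$ list $p$ recursively in $p$, and let $v$ be as in Lemma~4.1 with $a=0$. By recursive saturation, there is an $\MM$-finite function $d$ on $[0,v)$ such that for all $n<\omega$ and $x<v$,
$$d(x)\geq n\iff\MM\models\bigwedge_{l<n}\theta_l(x).$$
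Thus $x<v$ realizes $p$ iff $d(x)$ is nonstandard. Replace $v,d$ by their images under the $g$ of Lemma~4.1(2). Then we also have $z\in N$ such that $G_z\leq G_d$ and $A\times\{z\}$ is pure.

Fix $y_0\in A$, and let $\rho'$ be the orbit map taking $\la y_0,z\ra$ to $d(\rho(y_0))$. By purity, $\rho'(\la y,z\ra)=d(\rho(y))$ for every $y\in A$. By Lemma~4.2(1), one of these values, say $e$, is least. It is nonstandard, so $\{x<v:d(x)\geq e\}$ is a pure set containing $\rho[A]$. \qed

\stm{Theorem 4.4}{Suppose that $\rho:Y\to M$ is an orbit map and $A\subseteq Y$ is pure. Then $\rho[A]$ is pure.}

{\it Proof}. We must show that $\rho[A]$ is $\MM$-finite. Fix $y\in A$. By Lemma~3.3, there are $x_1\in M$ and $y_1\in N$ such that
$$G_{y_1}\leq G_{x_1}\leq G_y\leq G_{\rho(y)}.$$
Let $\tau$ be the orbit map from $\NN$ to $\MM$ taking $y_1$ to $x_1$, and let $\sigma$ be the orbit map from $\MM$ to $\NN$ taking $x_1$ to $y$. There are Skolem terms $s,s'$ such that $y=s(y_1)$ in $\NN$ and $\rho(y)=s'(x_1)$ in $\MM$. Then $\sigma\tau$ agrees with $s$ on the orbit of $y_1$, and $\rho\sigma$ agrees with $s'$ on the orbit of $x_1$.

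For each $\theta\in\tp(y_1)$, every element of $A$ has an $s$-preimage satisfying $\theta$, and the least such preimages form an $\NN$-finite set. By recursive saturation, there is a pure subset $A_1$ of the orbit of $y_1$ such that $s[A_1]=A$. By Lemma~4.3, $\tau[A_1]$ is contained in a pure set $D\subseteq M$. By Lemma~4.2(2), with the models interchanged, $D'=D\cap\sigma^{-1}[A]$ is $\MM$-finite. Since $\tau[A_1]\subseteq D'$, we have $\sigma[D']=A$. Therefore $\rho[A]=s'[D']$, which is $\MM$-finite. \qed

\sect{5}{The Proof of Theorem 4} For $0<n\in N$, a {\it counter for} $n$ is a pair $(A,\rho)$ such that $A\subseteq N$ is pure, $|A|=n$, and $\rho$ is an orbit map from $\NN$ to $\MM$ that is defined and one-to-one on $A$. By Theorem~4.4, a counter determines an element $|\rho[A]|$ of $M$.

\stm{Lemma 5.1}{Suppose that $A_1,A_2\subseteq N$ are pure and $0<n\in N$. Then there is a counter $(A,\rho)$ for $n$ such that $A_1\times A$ and $A_2\times A$ are pure.}

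{\it Proof}. Let $x\in M$ realize a minimal type, and let $y_0\in[x]$. By Proposition~1.1(1), an automorphism fixing $\gap(x)$ fixes $x$, so $G_{y_0}\leq G_x$. Let $\rho:Y\to M$ be the orbit map taking $y_0$ to $x$. Then $[\rho(y)]=[y]$ for all $y\in Y$. So it suffices to find an $\NN$-finite $A$ such that:
\begin{itemize}
\item[(a)] every element of $A$ realizes $\tp(y_0)$;
\item[(b)] $|A|=n$, and $y\ll y'$ whenever $y<y'$ are in $A$;
\item[(c)] $A_1\times A$ and $A_2\times A$ are pure.
\end{itemize}
These conditions are expressed by a set of formulas recursive in $\tp(y_0)$. Let $\theta\in\tp(y_0)$. Since $0\ll y_0$, the formula $\theta$ defines an unbounded set, so it belongs to a minimal type $p$ realized in $\NN$. By recursive saturation, there is an $\NN$-finite set of $n$ realizations of $p$, all above the gap of $\max(A_1\cup A_2)$. Its elements satisfy $\theta$, and it satisfies (b) and (c) by Proposition~1.1. Thus (a)--(c) are finitely satisfiable, and $A$ exists. \qed

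\bigskip

In particular, every $n>0$ has a counter. If $(A_1,\rho_1)$ and $(A,\rho)$ are counters and $A_1\times A$ is pure, then we write $\rho_1\times\rho$ for the orbit map $\la y_1,y\ra\mapsto\la\rho_1(y_1),\rho(y)\ra$ on the orbit containing $A_1\times A$.

\stm{Lemma 5.2}{If $(A_1,\rho_1)$ and $(A_2,\rho_2)$ are counters for the same $n$, then $|\rho_1[A_1]|=|\rho_2[A_2]|$.}

{\it Proof}. Let $(A,\rho)$ be as in Lemma~5.1. For $i=1,2$, the graph of the increasing bijection from $A_i$ onto $A$ is a pure subset of $A_i\times A$. By Theorem~4.4, its image under $\rho_i\times\rho$ is $\MM$-finite. This image is the graph of a bijection from $\rho_i[A_i]$ onto $\rho[A]$. \qed

\bigskip

We can now prove Theorem~4. Define $\eta:N\to M$ by letting $\eta(0)=0$ and
$$\eta(n)=|\rho[A]|\quad\mbox{for any counter $(A,\rho)$ for $n$}.$$

{\it The map $\eta$ is an embedding.} Clearly, $\eta(1)=1$ and $\eta(n)>0$ for $n>0$. Let $m,n>0$. Splitting a counter for $m+n$ into its first $m$ and last $n$ elements gives counters for $m$ and $n$, so $\eta(m+n)=\eta(m)+\eta(n)$. In particular, $\eta$ is strictly increasing. Next, let $(A_1,\rho_1)$ be a counter for $m$. By Lemma~5.1, there is a counter $(A,\rho)$ for $n$ such that $A_1\times A$ is pure. Then $(A_1\times A,\rho_1\times\rho)$ is a counter for $mn$ with image $\rho_1[A_1]\times\rho[A]$. Hence $\eta(mn)=\eta(m)\eta(n)$.

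\smallskip

{\it It is equivariant.} If $(A,\rho)$ is a counter for $n$ and $g\in G$, then $(g[A],\rho)$ is a counter for $gn$, and $\rho[g[A]]=g[\rho[A]]$. So $\eta(gn)=g\eta(n)$.

\smallskip

{\it It is onto.} Let $(A,\rho)$ be a counter for $n$, and let $x\in M$ with $0<x<\eta(n)$. Let $B$ consist of the first $x$ elements of $\rho[A]$. By Lemma~4.2(2), $A'=A\cap\rho^{-1}[B]$ is $\NN$-finite, and then $\eta(|A'|)=x$. So the range of $\eta$ is an initial segment of $M$. Since $\eta$ is one-to-one and equivariant, $G_{\eta(y)}=G_y$ for all $y\in N$. By Lemma~3.3, every element of $M$ is therefore in $\scl(\eta(y))$ for some $y$. As $\MM$ has no last gap, the range of $\eta$ is unbounded, so it is $M$.

\smallskip

Thus $f=\eta^{-1}$ is an isomorphism from $\MM$ onto $\NN$, and equivariance says that $\alpha(g)=fgf^{-1}$ for all $g\in G$.

Finally, suppose that $f'$ is another such isomorphism. Then $h=f^{-1}f'$ is in the center of $G$. For each $a\in M$ we get $G_{h(a)}=G_a$, so $\scl(h(a))=\scl(a)$. Hence $h$ fixes every gap, and it is trivial by Lemma~1.4. This completes the proof of Theorem~4. \qed

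\sect{6}{Some Consequences} In Corollary~5, the equivalence of (1) and (2) follows from Theorem~4, and the equivalence of (2) and (3) is the classification recalled at the start of the paper.

\bigskip

{\it Proof of Corollary 6}. For each $X\subseteq\omega$ of degree ${\bf 0}'$, build a completion $T_X$ in the usual way. At stage $n$ we have a consistent finite extension of \pa. Add its Rosser sentence if $n\in X$, and add the negation of that sentence otherwise. Then add the $n$-th sentence of the language if this is consistent, and add its negation otherwise. The construction is recursive in $X$. Conversely, the stages, and hence $X$, can be computed uniformly from $T_X$. So $T_X$ has degree ${\bf 0}'$, and different sets $X$ give different completions. By Corollary~5, any infinite list of distinct $T_X$'s has the first required property.

If ${\mathfrak X}$ is a countable Scott set and $T\in{\mathfrak X}$ is a completion of \pa, then $T$ has a countable, recursively saturated model with standard system ${\mathfrak X}$ (Wilmers; see \cite[Theorem~1.1]{s}). Taking ${\mathfrak X}$ to be the family of arithmetical sets gives the arithmetically saturated models $\MM_i$. \qed

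\bigskip

The case $\MM=\NN$ of Theorem~4 determines the automorphisms of the group itself.

\stm{Corollary 6.1}{If $\MM$ is a countable, recursively saturated model of \pa, then $\aut(\MM)$ is a complete group$:$ its center is trivial, and each of its automorphisms is inner.}

Countability was used in \S\S1--3, and we have proved nothing about uncountable models. Lemma~6.4 of \cite{s}, which is stated there without proof, would combine with Corollary~5 to show that saturated models of \pa\ with isomorphic automorphism groups have the same theory. One can ask for the full analogue of Theorem~4.

\bigskip

{\it Question} 6.2: Is every isomorphism between the automorphism groups of two saturated models of \pa\ induced by an isomorphism between the models?

\end{document}
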